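\documentclass[reqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}

\newcommand{\V}{\mathrm{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{zc}{Zassenhaus Conjecture (ZC)}
\newtheorem*{spp}{Spectrum Problem (SP)}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title{On the Spectrum Problem for Alternating and Symmetric Groups}
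\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every sufficiently large $n$ the integral group ring of $A_n$ contains a normalized torsion unit whose order exceeds the order of every permutation of $n$ letters. Hence the Spectrum Problem has a negative answer, and the Zassenhaus Conjecture is false, for all but finitely many alternating and symmetric groups. Moreover, almost every positive integer is, for some $n$, the order of a normalized unit of $\ZZ A_n$ but not of an element of $S_n$. The proofs rest on a bound for Brauer characters of symmetric groups that is uniform in the characteristic.
\end{abstract}

\maketitle

\section{Introduction}

A finite group $G$ is contained in the group $\V(\ZZ G)$ of units of augmentation one of its integral group ring. How closely do the other torsion elements of $\V(\ZZ G)$ resemble the elements of $G$? Zassenhaus proposed the following answer \cite{Za}.

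\begin{zc}
Every torsion element of $\V(\ZZ G)$ is conjugate in $\QQ G$ to an element of $G$.
\end{zc}

This is true for nilpotent groups \cite{We}, for $A_5$ \cite{LP} and for $A_6$ \cite{HeA6}. Eisele and Margolis found metabelian counterexamples \cite{EM1}, and later took up the search for counterexamples among simple groups \cite{EM2}. A much weaker question concerns only the orders of units \cite[Problem~8]{Se}.

\begin{spp}
Is the order of every torsion element of $\V(\ZZ G)$ the order of an element of $G$?
\end{spp}

The answer is positive for units of prime power order \cite{CL}, for solvable groups \cite{HeSolv} and for Frobenius groups \cite{KK}; see the survey \cite{MR}. Its restriction to products of two primes is the Prime Graph Question. For $A_n$ and $S_n$, B\"achle and Caicedo \cite{BC} answered that question positively when both primes exceed $n/3$, and when $n\le 17$. B\"achle and Margolis \cite{BM} then did so for all primes and all $n$.

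We show that these results do not extend to arbitrary orders. They fail in every large degree and for almost every order.

\begin{thmA}\leavevmode
\begin{enumerate}
\item For every sufficiently large $n$, the group $\V(\ZZ A_n)$ contains a torsion unit whose order is greater than the order of every element of $S_n$.
\item For all positive integers $m$ outside a set of natural density zero, there is an $n$ such that $\V(\ZZ A_n)$ has an element of order $m$ and $S_n$ has none.
\end{enumerate}
\end{thmA}

Thus (SP) has a negative answer for all but finitely many almost simple groups with an alternating socle. It also follows that (ZC) fails for every finite group that contains a large alternating group (Corollary~\ref{cor:ZC}).

Theorem~A comes from an existence theorem for units of prescribed order. For a finite set $\Gamma$ of primes, let $N_\Gamma$ be the sum and $m_\Gamma$ the product of its members. Call $\Gamma$ \emph{$d$-full} if each of $N_\Gamma-1,\dots,N_\Gamma-d$ is a sum of members of $\Gamma$, repetitions being allowed.

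\begin{thmB}
For every positive integer $k$ and every $\epsilon>0$ there is an integer $d$ with the following property. Let $\Pi$ be a set of $k$ primes, each at least $\max\{d,N_\Pi^{\epsilon}\}$, that contains three pairwise disjoint $d$-full subsets. Then $\V(\ZZ S_n)$ has an element of order $m_\Pi$ for
\[ n=3+\sum_{p\in\Pi}(p-1). \]
\end{thmB}

A permutation of order $m_\Pi$ needs $k-3$ more letters. On the other hand, a normalized unit of order $m_\Pi$ that acts faithfully on $\QQ^n$, as ours do, can exist only if $n\ge 1+\sum_{p\in\Pi}(p-1)$. We have not computed the degree from which Theorem~A(1) holds.

The idea is that Brauer characters of symmetric groups can hardly distinguish permutations whose non-trivial cycles are all long, except by their numbers of fixed points. Section~\ref{sec:brauer} makes this precise. A product of long cycles can therefore be imitated very accurately by an integral combination of permutations that move fewer points. In Section~\ref{sec:units} we take such combinations as partial augmentations and realize them by units, first over every $\ZZ_\ell$ and then over $\ZZ$. This local-to-global strategy follows \cite{EM1}, which builds on \cite{CW}. Section~\ref{sec:appl} deduces Theorem~A.

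\section{Preliminaries}

Throughout, $\ell$ is a prime, $\ZZ_\ell$ is the ring of $\ell$-adic integers and $\FF$ is an algebraic closure of $\FF_\ell$. A \emph{Brauer character} of $S_n$ is the Brauer character of a non-zero $\FF S_n$-module. Its values are integers. For $\ell>n$ these are the ordinary characters. \emph{Implied constants, and the meaning of ``sufficiently large'', never depend on $\ell$.}

We record cycle types by monomials in $\QQ[x_2,x_3,\dots]$. The monomial $x_{r_1}\cdots x_{r_c}$ stands for a permutation whose non-trivial cycles have lengths $r_1,\dots,r_c$, and its \emph{weight} is $r_1+\dots+r_c$. The weight $\wt W$ of a polynomial $W$ is the largest weight of its monomials. Call $W$ \emph{$\ell$-regular} if it involves no $x_r$ with $\ell\mid r$. If $W$ is $\ell$-regular and $\wt W\le n$, then $\varphi(W)$ is defined by linearity for every Brauer character $\varphi$ of $S_n$. Put
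\[ \|W\|_n=\max_\varphi\frac{|\varphi(W)|}{\varphi(1)}. \]
More generally, if $W=\sum_j x_\ell^jW_j$ has weight at most $n$ and the $W_j$ are $\ell$-regular, put $\|W\|_n=\sum_{j\le n/\ell}\|W_j\|_{n-j\ell}$.

Suppose that $\varphi$ restricts to $\sum_i\psi_i\times\psi_i'$ on $S_a\times S_b$. For $\ell$-regular $W,W'$ of weights at most $a,b$ we have
\begin{equation}\label{eq:prod}
\varphi(WW')=\sum_i\psi_i(W)\,\psi_i'(W').
\end{equation}
Hence the seminorms $\|\cdot\|_n$ satisfy
\begin{equation}\label{eq:norm}
\|WW'\|_{a+b}\le\|W\|_a\|W'\|_b,\qquad \|W\|_{n+1}\le\|W\|_n,
\end{equation}
also when $x_\ell$ occurs. Monomials have norm $1$.

Let $\Sigma$ be a finite set of primes and $C_\Sigma$ the cyclic group of order $m_\Sigma$. For $\gamma\in C_\Sigma$ let $T(\gamma)$ be the set of primes dividing the order of $\gamma$. Recall that the \emph{partial augmentations} of an element of a group ring are the sums of its coefficients over the conjugacy classes.

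\begin{definition}
A \emph{family of degree $n$ on $\Sigma$} is a tuple $E=(E_T)_{T\subseteq\Sigma}$ with $E_T\in\ZZ[x_q:q\in T]$, $\wt E_T\le n$ and
\[ E_T|_{x_q=1}\equiv E_{T\setminus\{q\}}\pmod q\qquad\text{for all }q\in T. \]
A homomorphism $u\colon C_\Sigma\to(RS_n)^\times$, where $R$ is $\ZZ$ or $\ZZ_\ell$, \emph{realizes $E$ over $R$} if for each $\gamma$ the partial augmentations of $u(\gamma)$ are the coefficients of $E_{T(\gamma)}$.
\end{definition}

Define a class function on $S_n\times C_\Sigma$ by
\[ \theta_E(g,\gamma)=|C_{S_n}(g)|\cdot\big(\text{coefficient in $E_{T(\gamma)}$ of the cycle type of $g$}\big). \]
The double action lattice $M(u)$ is $RS_n$ with the action $(g,\gamma)a=g\,a\,u(\gamma)^{-1}$. Computing traces in the basis $S_n$ shows that $u$ realizes $E$ if and only if $M(u)$ has character $\theta_E$. If $R=\ZZ_\ell$ and $D$ is an $\FF S_n$-module, evaluation at $1$ gives an isomorphism of $C_\Sigma$-modules
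\begin{equation}\label{eq:hom}
\Hom_{S_n}(\FF\otimes M(u),D)\cong D,
\end{equation}
where $C_\Sigma$ acts on the right-hand side through $u$.

For $\ell\notin\Sigma$, a Brauer character $\varphi$ and $S\subseteq\Sigma$, put
\[ \mu_S(E,\varphi)=\frac1{m_\Sigma}\sum_{T\subseteq\Sigma}w_{S,T}\,\varphi(E_T),\qquad w_{S,T}=(-1)^{|T\cap S|}\prod_{q\in T\setminus S}(q-1). \]
This is the inner product of $\gamma\mapsto\varphi(E_{T(\gamma)})$ with any linear character of order $m_S$. It is the multiplicity used by Luthar, Passi and Hertweck \cite{LP,HeBr}. Note that $\sum_T|w_{S,T}|\le m_\Sigma$.

The field $\FF_\ell$ splits $S_n$. So every irreducible Brauer character $\varphi$ belongs to an indecomposable projective $\ZZ_\ell S_n$-lattice $P_\varphi$. Let $L_S=\ZZ_\ell\otimes_\ZZ\ZZ[\zeta]$, with a generator of $C_\Sigma$ acting as the primitive $m_S$-th root of unity $\zeta$. Its character is the sum of the linear characters of order $m_S$.

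\begin{lemma}\label{lem:local}
Let $E$ be a family of degree $n$ on $\Sigma$.
\begin{enumerate}
\item If $\ell\notin\Sigma$, the $\mu_S(E,\varphi)$ are integers, and $\theta_E$ is the character of the virtual projective lattice $\sum_{\varphi,S}\mu_S(E,\varphi)\,P_\varphi\otimes L_S$, with $\varphi$ running over the irreducible Brauer characters.
\item If $E_\emptyset=1$ and $\theta_E$ is the character of a $\ZZ_\ell[S_n\times C_\Sigma]$-lattice that is projective over $S_n$, then $E$ is realized over $\ZZ_\ell$.
\item If $\ell\notin\Sigma$, $E_\emptyset=1$ and all $\mu_S(E,\varphi)\ge0$, then $E$ is realized over $\ZZ_\ell$. In the resulting action of $C_\Sigma$ on a simple module with Brauer character $\varphi$, each linear character of order $m_S$ has multiplicity $\mu_S(E,\varphi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $q\in T$. Setting $x_q=1$ replaces each permutation in $E_T$ by its $q'$-part. Hence $\varphi(E_T)\equiv\varphi(E_{T\setminus\{q\}})\pmod q$. As $w_{S,T}\equiv-w_{S,T\setminus\{q\}}\pmod q$, the sum defining $\mu_S$ is divisible by every $q\in\Sigma$. If $\Phi_\varphi$ is the character of $P_\varphi$, the orthogonality relations give $\theta_E(g,\gamma)=\sum_\varphi\Phi_\varphi(g)\varphi(E_{T(\gamma)})$, which is the second assertion.

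(2) The restriction of the lattice to $S_n$ is projective and has the regular character, so it is free of rank one. The commuting action of $C_\Sigma$ is then given by right multiplications. Thus the lattice has the form $M(u)$.

(3) Combine (1), (2) and \eqref{eq:hom}.
\end{proof}

Using the eigenvalue $1$ to pass from $\ell$-adic to integral units is an idea from \cite{EM1}. For symmetric groups the argument is short.

\begin{lemma}\label{lem:global}
Suppose that $E$ is realized over $\ZZ_\ell$ for every $\ell$, and that $\mu_\emptyset(E,\chi)>0$ for every ordinary irreducible character $\chi$ of $S_n$. Then $E$ is realized by a homomorphism $C_\Sigma\to\V(\ZZ S_n)$.
\end{lemma}

\begin{proof}
Let $u_\ell$ realize $E$ over $\ZZ_\ell$, and write $\QQ S_n=\prod_\chi M_{\chi(1)}(\QQ)$. The function $\gamma\mapsto\chi(E_{T(\gamma)})=\chi(u_\ell(\gamma))$ is a rational valued character of degree $\chi(1)$ of a cyclic group, so it is afforded over $\QQ$. This yields a homomorphism $u\colon C_\Sigma\to(\QQ S_n)^\times$ and elements $a_\ell\in(\QQ_\ell S_n)^\times$ with $a_\ell^{-1}ua_\ell=u_\ell$. In each component $u$ has a trivial summand, so its centralizer over $\QQ_\ell$ contains elements of every non-zero determinant. We may therefore assume that $a_\ell\in\prod_\chi\SL_{\chi(1)}(\QQ_\ell)$.

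Choose a finite set $\mathcal L$ of primes such that $R=\ZZ[1/\ell:\ell\in\mathcal L]$ satisfies $u(C_\Sigma)\subseteq RS_n=\prod_\chi M_{\chi(1)}(R)$. The ring $R$ is dense in $\prod_{\ell\in\mathcal L}\QQ_\ell$, and special linear groups over fields are generated by elementary matrices. So there is an $a\in\prod_\chi\SL_{\chi(1)}(R)$ that lies in the open set $a_\ell(\ZZ_\ell S_n)^\times$ for every $\ell\in\mathcal L$. Then $a^{-1}ua$ takes values in $RS_n$ and in $\ZZ_\ell S_n$ for all $\ell\in\mathcal L$, hence in $\ZZ S_n$. These values are normalized, by the hypothesis for the trivial character.
\end{proof}

\section{Brauer Characters at Long Cycles}\label{sec:brauer}

An ordinary irreducible character value of $S_n$ is bounded in terms of the number of cycles of the permutation alone; see \cite{La}. We need a substitute for Brauer characters. We measure the size of a simple module by a variant of the rank introduced by Kleshchev, Larsen and Tiep \cite{KLT}.

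Fix $s\in\{3,5\}$ with $s\ne\ell$. A \emph{double cycle} is a product of two disjoint $s$-cycles. A tuple $\omega$ of $2sj$ distinct points determines $j$ disjoint double cycles $\tau_1,\dots,\tau_j$ and the idempotent
\[ f_\omega=\prod_{i=1}^j\Big(1-\frac{1+\tau_i+\dots+\tau_i^{s-1}}s\Big)\in\FF S_n. \]
Put $f=(1-\frac1s)(1-x_s^2)$. If $D$ has Brauer character $\varphi$, then $\dim f_\omega D=\varphi(f^j)$. In particular $\varphi(f^j)$ is a non-negative integer that does not increase with $j$. The \emph{rank} of $\varphi$ is the largest $j\le n/(2s)$ with $\varphi(f^j)\ne0$.

We use the following result of James \cite[Theorem~7 and Appendix]{Ja2}. If $n\ge15$, then in any characteristic a simple $S_n$-module of dimension less than $n(n-5)/2$ is, up to a sign twist, a composition factor of the natural permutation module. These modules have rank at most $1$.

\begin{lemma}\label{lem:rank}
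Fix $j\ge1$, let $n$ be sufficiently large, and let $D$ be a simple $\FF S_n$-module with Brauer character $\varphi$.
\begin{enumerate}
\item If $\varphi$ has rank at least $j$, no non-zero vector of $D$ is annihilated by all $f_\omega$ with $\omega$ of length $2sj$.
\item We have $\varphi(1)\le n^{10j}\max\{1,\varphi(f^j)\}$.
\item If $\varphi$ has rank less than $j$, there is a polynomial $F(t)$ of degree at most $10j$ such that $\varphi(g)=F(\fix g)$ for every even $\ell$-regular $g$ whose non-trivial cycles are longer than $10j$. Here $\fix g$ is the number of fixed points. We can take $F$ from a finite set that depends only on $j$ and consists of $1$, $t-1$, $t-2$ and polynomials of degree at least $2$ with positive leading coefficient.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the rank is at least $j$. The common kernel of the $f_\omega$ is a proper submodule, so it is zero. There are at most $n^{10j}$ tuples $\omega$, which gives (2) in this case.

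Suppose that the rank is $i<j$, and let $\omega$ have length $r=2si\le10j$. Every double cycle disjoint from $\omega$ acts trivially on $f_\omega D\neq0$, hence so does $A_{n-r}$. Therefore $D$ or $D\otimes\sgn$ is a quotient of the permutation module $M^{(n-r,1^r)}$. This completes (2). It also shows that, up to a sign twist, $D=D^\lambda$ for some $\lambda$ in the set $\Lambda$ of partitions of $n$ with $\lambda_1\ge n-10j$. We use the notation of \cite{Ja1}.

The composition length of $M^\lambda$, for $\lambda\in\Lambda$, is bounded in terms of $j$. Indeed, by the kernel intersection theorem \cite[17.18]{Ja1}, $M^\lambda/S^\lambda$ embeds in a direct sum of $n-\lambda_1$ modules $M^\nu$ with $\nu\rhd\lambda$. The module $S^{\lambda\perp}$ is dual to $M^\lambda/S^\lambda$, and $S^\lambda/(S^\lambda\cap S^{\lambda\perp})$ is simple or zero. So the length of $M^\lambda$ is at most one plus twice the sum of the lengths of these $M^\nu$. As $|\Lambda|$ is bounded, induction along the dominance order gives the bound.

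For an $\ell$-regular partition $\lambda$, the module $M^\lambda$ has the composition factor $D^\lambda$ once, and its other factors are $D^\nu$ with $\nu\rhd\lambda$ \cite[12.1]{Ja1}. Hence, on even $\ell$-regular elements, $\varphi$ is a combination of the characters of the $M^\nu$, $\nu\in\Lambda$, with bounded integer coefficients. At an element $g$ as in (3) with $t$ fixed points, the character of $M^\nu$ has the value
\[ \frac{t(t-1)\cdots(t-(n-\nu_1)+1)}{\nu_2!\,\nu_3!\cdots}. \]
This gives $F$ in a finite set. Since $F(n)=\varphi(1)>0$ and $n$ is large, the leading coefficient is positive. If $\deg F\le1$, then $\varphi(1)=O(n)$, and by James' result we may take $F\in\{1,t-1,t-2\}$.
\end{proof}

\begin{theorem}\label{th:bound}
Fix $c,j\ge1$ and $e\ge0$. Let $g\in S_n$ be $\ell$-regular, with at most $c$ non-trivial cycles and at most $e$ fixed points. Every irreducible Brauer character $\varphi$ of rank at least $j$ satisfies
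\[ |\varphi(g)|=O(n^{2c-j})\,\varphi(1), \]
where the implied constant depends only on $c,j,e$.
\end{theorem}

\begin{proof}
We may assume that $n$ is large. Let $D$ afford $\varphi$.

\emph{Step 1: replacing a cycle by cycles of $s$-power length.}
Take a complex vector space with basis $v_\beta$, $\beta\ge-n$, and put $v_\beta=0$ for $\beta<-n$. For $|\lambda|\le n$ identify the ordinary character $\chi_\lambda$ with $v_{\lambda_1-1}\wedge\dots\wedge v_{\lambda_n-n}$. For $r\geq 1$ and $z\in\mathbb C^\times$ let $b_r(z)$ be the derivation induced by $v_\beta\mapsto z^\beta v_{\beta-r}$. Evaluation on the $v_\beta$ gives the classical relation (cf.\ \cite{KR})
\[ [b_r(z),b_{r'}(z')]=(z^{-r'}-z'^{\,-r})\,b_{r+r'}(zz'). \]
The Murnaghan--Nakayama rule says that $(b_r(1)\chi)(h)$ is the value of $\chi$ at the product of $h$ and a disjoint $r$-cycle. The operator $b_1(z)$ removes one box in all possible ways, with coefficient $z^\beta$ for a box of content $\beta$.

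Let $r$ be the length of a non-trivial cycle of $g$. Use the expansion in base $s$ to write $r-2=r_1+\dots+r_t$, where the $r_i$ are powers of $s$ and $t\le(s-1)(1+\log_sn)$. Then
\begin{equation}\label{eq:comm}
\big[b_1(z^{-1}),[b_{r_1}(1),\dots,[b_{r_t}(1),b_1(z)]\dots]\big]=\kappa(z)\,b_r(1),
\end{equation}
with $\kappa(z)=(z^{r-1}-z^{-1})\prod_i(1-z^{-r_i})$. As $r$ and the $r_i$ are prime to $\ell$, the product of $|\kappa(z)|$ over the primitive $\ell$-th roots of unity is $\ell^{t+1}$. Choose such a root with $|\kappa(z)|\ge1$. The left side of \eqref{eq:comm} expands into $2^{t+1}=O(n^{7/4})$ words, because $(s-1)\log_s2<7/4$.

Let $\chi$ be a virtual character that restricts to $\varphi$ on $\ell$-regular elements. We obtain $\varphi(g)$ from $\chi$ by applying $b_r(1)$ once for every cycle of $g$, including the fixed points. Substitute \eqref{eq:comm} for each non-trivial cycle. This expresses $\varphi(g)$ as a combination, with coefficients of modulus at most $1$, of $O(n^{7c/4})$ numbers $w\chi$. Here $w$ is a word of $O(\log n)$ letters, each of the form $b_{s^i}(1)$ or $b_1(z)$ with $z$ a primitive $\ell$-th root of unity. It suffices to show that
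\begin{equation}\label{eq:word}
|w\chi|=O\big((\log n)^{10j}n^{-j}\big)\dim D.
\end{equation}

\emph{Step 2: reduction to a fixed space.}
The letters of $w$, read from left to right, cut $\{1,\dots,n\}$ into consecutive intervals of $s$-power length. The longest has length $\gg n$. Let $Y$ be the corresponding Young subgroup, and let $h\in Y$ act as a full cycle on each interval. Let $a_1,\dots,a_v$ be the points belonging to the letters $b_1(z_1),\dots,b_1(z_v)$ with $z_i\neq1$.

On Brauer characters of $S_a$, removing a box of residue $i\in\FF_\ell$ corresponds to taking the generalized $i$-eigenspace of the Jucys--Murphy element $\sum_{b<a}(b\;a)$ \cite[Section~11.2]{Kl}. The Jucys--Murphy elements at $a_1,\dots,a_v$ commute with each other and with $Y$. Their simultaneous generalized eigenspaces $D_{\mathbf i}$, $\mathbf i\in\FF_\ell^v$, are thus $Y$-modules with direct sum $D$. If $\varphi_{\mathbf i}$ is the Brauer character of $D_{\mathbf i}$, applying the letters one at a time gives
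\[ w\chi=\sum_{\mathbf i}z_1^{i_1}\cdots z_v^{i_v}\,\varphi_{\mathbf i}(h). \]

Let $Q$ be a Sylow $s$-subgroup of $Y$ containing $h$. It has one direct factor $Q_a=C_s\wr\dots\wr C_s$ for every interval of length $s^a$, and $|Q_a:Q_a'|=s^a$. Hence $|Q:Q'|=|C_Y(h)|\ge|C_Q(h)|$. By column orthogonality, every non-linear irreducible character of $Q$ vanishes at $h$. As $Q$ is an $\ell'$-group, we get $|\varphi_{\mathbf i}(h)|\le\dim D_{\mathbf i}^{Q'}$. Therefore
\[ |w\chi|\le\dim D^{Q'}. \]

\emph{Step 3: bounding the fixed space.}
A point stabilizer in $Q_a$ is $\prod_{b<a}Q_b^{\,s-1}$, and $Q_b'$ has at most $s$ orbits on its $s^b$ points. So the stabilizer in $Q$ of a tuple of at most $10j$ points is a product of $O(\log n)$ groups $Q_b$, and its derived subgroup has $O(\log n)$ orbits on points. This derived subgroup lies in the stabilizer in $Q'$. Choosing one point at a time, we see that $Q'$ has $O((\log n)^{10j})$ orbits on the tuples $\omega$ of length $2sj$.

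For $y\in Q'$ and $\xi\in D^{Q'}$ we have $f_{y\omega}\xi=yf_\omega\xi$. By Lemma~\ref{lem:rank}(1), it follows that $D^{Q'}$ embeds in $\bigoplus_\omega f_\omega D^{Q'}$, with $\omega$ running over orbit representatives only.

The factor of $Q$ on the longest interval contains $\gg n$ disjoint $s$-cycles that are conjugate in $Q$. The quotient of any two lies in $Q'$. So for each $\omega$ the group $Q'$ contains $M\gg n$ double cycles that are disjoint from each other and from $\omega$. They act trivially on $f_\omega D^{Q'}$. Together with the $j$ double cycles of $\omega$, they form a set of $M+j$ disjoint double cycles. For each subset of size $j$, consider the sum of those simultaneous eigenspaces in $D$ on which exactly the members of the subset act non-trivially. These $\binom{M+j}j$ subspaces are independent and conjugate under $S_n$, and one of them contains $f_\omega D^{Q'}$. Hence
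\[ \dim f_\omega D^{Q'}\le\binom{M+j}{j}^{-1}\dim D=O(n^{-j})\dim D, \]
and \eqref{eq:word} follows.
\end{proof}

Given $\epsilon>0$ and $e\geq 0$, call $g\in S_n$ \emph{long} if it has at most $e$ fixed points and the lengths of its other cycles are odd, prime to $\ell$ and at least $n^\epsilon$. The number of cycles may now be unbounded.

\begin{corollary}\label{cor:long}
Fix an integer $B\ge1$ and put $J=B+8$. The following hold with implied constants depending only on $B,\epsilon,e$.
\begin{enumerate}
\item If $g$ is long and $\varphi$ is irreducible of rank at least $J$, then $|\varphi(g)|=O(n^{-B})\varphi(1)$.
\item If $g$ is long and $\varphi$ is irreducible with $\varphi(1)>1$, then $|\varphi(g)|=O(n^{-1})\varphi(1)$.
\item Let $W=\sum_ia_ig_i$ with all $g_i$ long. If $\sum_ia_iF(\fix g_i)=0$ for all polynomials $F$ of degree at most $10J$, then $\|W\|_n=O(n^{-B})\sum_i|a_i|$.
\item There is an $e_0$, depending only on $B$, such that $\varphi(g)\ge-O(n^{-B})\varphi(1)$ for all Brauer characters $\varphi$ and all long $g$ with $\fix g\ge e_0$.
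\end{enumerate}
\end{corollary}

\begin{proof}
We may assume that $n$ is large. Among five integers prime to $\ell$, either some three or all five have a sum prime to $\ell$. Indeed, if $\ell$ divides all sums of three, then the integers are congruent modulo $\ell$ and $\ell=3$.

So if a long $g$ has at least five non-trivial cycles, the product $h$ of some three or five of them moves $r$ points with $r$ odd and prime to $\ell$. Fix $j$ with $\epsilon(j-10)\ge B+1$. Irreducible Brauer characters of $S_r$ of rank less than $j$ agree at $h$ and $x_r$, by Lemma~\ref{lem:rank}(3). Theorem~\ref{th:bound} applies to the others. Hence
\[ \|h-x_r\|_r=O(r^{10-j})=O(n^{-B-1}). \]
By \eqref{eq:norm}, replacing $h$ by an $r$-cycle changes $\varphi(g)$ by $O(n^{-B-1})\varphi(1)$, and the new permutation is again long. After fewer than $n$ such steps at most four non-trivial cycles remain. Theorem~\ref{th:bound} with $c=4$ now gives (1).

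It suffices to prove the other statements for irreducible $\varphi$. They follow from (1) if the rank is at least $J$, and from Lemma~\ref{lem:rank}(3) otherwise. For (4), choose $e_0$ so that the finitely many polynomials $F$ are positive on $[e_0,\infty)$.
\end{proof}

\section{Units of Squarefree Order}\label{sec:units}

In this section we prove Theorem~B. Its hypothesis can be met by conditions on the sizes of the primes alone.

\begin{example}\label{ex:triple}
Let $a,b\ge d$ be distinct primes and let $p>ab$ be a prime. Every integer greater than $ab$ is a non-negative integral combination of $a$ and $b$. Hence $\{a,b,p\}$ is $d$-full.
\end{example}

Fix $k$ and $\epsilon$. A $d$-full set has at least two members, so we may assume that $k\ge6$. Put
\[ \delta=k-3,\qquad B=\lceil50k/\epsilon\rceil,\qquad J=B+8. \]
Let $\Pi$ be a set of $k$ primes with sum $N$, each at least $N^\epsilon$. Let $\Gamma_1,\Gamma_2,\Gamma_3\subseteq\Pi$ be pairwise disjoint and $(\delta+10J)$-full. It suffices to find a normalized unit of order $m_\Pi$ in $\ZZ S_{N-\delta}$ whenever $N$ is sufficiently large in terms of $k$ and $\epsilon$.

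All implied constants in this section depend only on $k$ and $\epsilon$. We apply Corollary~\ref{cor:long} with $\epsilon/2$ in place of $\epsilon$, and with a constant $e\geq e_0$ that bounds the integers $r$ chosen below. In degrees at least $N^\epsilon$ its error term is $O(N^{-50k})$. For $T\subseteq\Pi$ write $x_T=\prod_{q\in T}x_q$.

By Newton's interpolation formula there are \emph{integers} $a_r$, $\delta\le r\le\delta+10J$, such that $F(0)=\sum_ra_rF(r)$ for all polynomials $F$ of degree at most $10J$. By fullness there are monomials $h_{i,r}$ of weight $N_{\Gamma_i}-r$ in the variables $x_q$, $q\in\Gamma_i$. Put
\[ Y_i=\sum_ra_rh_{i,r},\qquad Z_i=x_{\Gamma_i}-Y_i. \]
These polynomials do not depend on $\ell$. By Corollary~\ref{cor:long}(3),
\begin{equation}\label{eq:Z}
\wt Y_i\le N_{\Gamma_i}-\delta,\qquad \|Z_i\|_{N_{\Gamma_i}}=O(N^{-50k})\quad\text{if }\ell\notin\Gamma_i.
\end{equation}

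For the estimates we also need a rational imitation of a single cycle. Let $p\in\Pi\setminus\{\ell\}$, and let $r$ run over the first $10J+1$ even integers $r\ge\delta$ with $\ell\nmid p-r$. These are bounded independently of $\ell$ and $p$. Lagrange interpolation gives bounded rationals $a_r'$ with $F(0)=\sum_ra_r'F(r)$ whenever $\deg F\le10J$. Put $y_p=\sum_ra_r'x_{p-r}$. As before,
\begin{equation}\label{eq:y}
\wt y_p\le p-\delta,\qquad\|x_p-y_p\|_p=O(N^{-50k}).
\end{equation}

Now let $\Sigma\subseteq\Pi$ have at least $k-1$ elements, and put $n_\Sigma=N_\Sigma-\delta$. Let $Z^\Sigma$ arise from $x_\Sigma$ by replacing the factor $x_{\Gamma_i}$ by $Z_i$ for every $\Gamma_i\subseteq\Sigma$. Define integers $\rho_T\in[0,m_\Sigma)$, for $T\subseteq\Sigma$, by $\rho_\Sigma=1$, by $\rho_T=0$ if $|\Sigma\setminus T|\ge2$, and by
\[ \rho_{\Sigma\setminus\{q\}}\equiv1\pmod q,\qquad\rho_{\Sigma\setminus\{q\}}\equiv0\pmod{m_\Sigma/q}. \]
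Then $\rho_T\equiv\rho_{T\setminus\{q\}}\pmod q$ whenever $q\in T$. Writing $|_T$ for the substitution $x_q=1$ for all $q\notin T$, put
\[ E^\Sigma_T=x_T-\rho_T\,Z^\Sigma|_T. \]
The coefficients of $E^\Pi$ will be the partial augmentations of our unit and its powers. The point is that the monomial $x_\Pi$ cancels in $E^\Pi_\Pi$.

We write $W\approx W'$ \emph{in degree $n$} if both polynomials have weight at most $n$ and $\|W-W'\|_n=O(N^{-49k})$.

\begin{lemma}\label{lem:approx}
Let $\Sigma=\Pi$ or $\Sigma=\Pi\setminus\{\ell\}$. Then $E^\Sigma$ is a family of degree $n_\Sigma$ with $E^\Sigma_\emptyset=1$, and in degree $n_\Sigma$ we have:
\begin{enumerate}
\item $E^\Sigma_T\approx x_T$ if $T\ne\Sigma$;
\item $E^\Sigma_\Sigma\approx Y_i\,x_{\Sigma\setminus\Gamma_i}$ if $\ell\notin\Gamma_i$;
\item $E^\Sigma_T\approx y_p\,x_{T\setminus\{p\}}$ if $\ell\notin\Sigma$ and $p\in T$.
\end{enumerate}
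\end{lemma}

\begin{proof}
Both $x_\Sigma-Z^\Sigma$ and the $x_T$ with $T\neq\Sigma$ have weight at most $n_\Sigma$, hence so do all $E^\Sigma_T$. The congruences for a family follow from those for the $\rho_T$.

If $\ell\notin\Gamma_i$, then $\Gamma_i\subseteq\Sigma$ and $Z^\Sigma=Z_iU_i$. The absolute values of the coefficients of $U_i$ have bounded sum, and $x_{\Sigma\setminus\Gamma_i}-U_i$ has weight at most $n_\Sigma-N_{\Gamma_i}$. Now (2) follows from \eqref{eq:norm}, \eqref{eq:Z} and
\[ E^\Sigma_\Sigma-Y_i\,x_{\Sigma\setminus\Gamma_i}=Z_i\,(x_{\Sigma\setminus\Gamma_i}-U_i). \]

For (1) we may assume that $T=\Sigma\setminus\{q\}$. One of the three sets $\Gamma_i$ contains neither $q$ nor $\ell$. Then $Z^\Sigma|_T=Z_i\cdot U_i|_T$ and $\wt U_i|_T\le n_\Sigma-N_{\Gamma_i}$. As $\rho_T\le N^k$, (1) follows.

For $T\ne\Sigma$, (3) follows from (1) and \eqref{eq:y}. For $T=\Sigma$, choose $\Gamma_i$ containing neither $p$ nor $\ell$, and use (2) together with
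\[ Y_ix_p-x_{\Gamma_i}y_p=Y_i(x_p-y_p)-Z_iy_p. \]
Both terms on the right have norm $O(N^{-50k})$ in degree $N_{\Gamma_i}+p-\delta$.
\end{proof}

We next show that the eigenvalue multiplicities are non-negative, with some room to spare.

\begin{proposition}\label{prop:pos}
Let $\ell$ be any prime and $\Sigma=\Pi\setminus\{\ell\}$. For every irreducible Brauer character $\varphi$ of $S_{n_\Sigma}$ and every $S\subseteq\Sigma$,
\[ \mu_S(E^\Sigma,\varphi)\ge N^{-2k}\varphi(f^{4k}). \]
If $\ell\notin\Pi$, then moreover $\mu_\emptyset(E^\Pi,\varphi)>0$.
\end{proposition}

\begin{proof}
Choose $p\in\Sigma$, with $p\in S$ if $S\ne\emptyset$. Put $\tilde x_p=y_p$, $\tilde x_q=x_q$ for $q\neq p$, and $\tilde x_T=\prod_{q\in T}\tilde x_q$. Let
\begin{equation}\label{eq:Psi}
\Psi=\sum_{T\subseteq\Sigma}w_{S,T}\,\varphi(\tilde x_T)=\varphi\Big(\prod_{q\in S}(1-\tilde x_q)\prod_{q\in\Sigma\setminus S}\big(1+(q-1)\tilde x_q\big)\Big).
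\end{equation}
By Lemma~\ref{lem:approx},
\begin{equation}\label{eq:muPsi}
\mu_S(E^\Sigma,\varphi)=\Psi/m_\Sigma+O(N^{-49k})\varphi(1).
\end{equation}
We claim that $\Psi\ge2^{-k}\varphi(f^{4k})$. This implies the first assertion. Indeed, by Lemma~\ref{lem:rank}(2) the error in \eqref{eq:muPsi} is $O(N^{-9k})\max\{1,\varphi(f^{4k})\}$. If $\varphi(f^{4k})\ne0$ we use $m_\Sigma\le N^k$. Otherwise $\mu_S(E^\Sigma,\varphi)$ is an integer greater than $-1$.

\emph{Assume $S\neq\emptyset$.} Let $q\in\Sigma\setminus\{p\}$, let $W_q$ be the factor of \eqref{eq:Psi} belonging to $q$, and let $\psi$ be an irreducible Brauer character of $S_q$. Then $\psi(W_q)$ is $q$ times the multiplicity of an eigenvalue of a $q$-cycle, so it is non-negative. If $\psi$ has rank at least $4$, Theorem~\ref{th:bound} gives $|\psi(x_q)|=O(q^{-2})\psi(1)$, and so $\psi(W_q)\ge\psi(1)/2$. In all cases
\[ \psi(W_q)\ge\tfrac12\psi(f^4). \]
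The same inequality holds for $W_p=1-y_p$ and the irreducible Brauer characters $\psi$ of $S_{p-\delta}$. Both sides vanish if $\psi(1)=1$, and otherwise Corollary~\ref{cor:long}(2) applies. Restricting $\varphi$ to $S_{p-\delta}\times\prod_{q\ne p}S_q$ and using \eqref{eq:prod}, we get $\Psi\ge2^{-|\Sigma|}\varphi(f^{4|\Sigma|})$. This proves the claim.

\emph{Assume $S=\emptyset$ and that $\varphi$ has rank at least $J$.} All $w_{\emptyset,T}$ are positive. For $\emptyset\ne T\ne\Sigma$, apply Corollary~\ref{cor:long}(4) to $x_T$ and the restriction of $\varphi$ to $S_{N_T+e_0}$. Together with \eqref{eq:y} this gives $\varphi(\tilde x_T)\ge-O(N^{-50k})\varphi(1)$. The same holds for $T=\Sigma$ by Corollary~\ref{cor:long}(1), as $\tilde x_\Sigma$ is a bounded combination of long elements of $S_{n_\Sigma}$. The term $T=\emptyset$ is $\varphi(1)$. Hence $\Psi\ge\varphi(1)/2$.

\emph{Assume $S=\emptyset$ and that $\varphi$ has rank less than $J$.} Let $F$ be the polynomial of Lemma~\ref{lem:rank}(3). By the choice of $y_p$ we have $\varphi(\tilde x_T)=F(n_\Sigma-N_T)$ for all $T$. This is positive for $T\ne\Sigma$, and equals $F(-\delta)$ for $T=\Sigma$. The terms of $\Psi$ with $|\Sigma\setminus T|\le1$ add up to
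\[ w_{\emptyset,\Sigma}\Big(F(-\delta)+\sum_{q\in\Sigma}\frac{F(q-\delta)}{q-1}\Big). \]
If $F=1$ or $\deg F\ge2$, this is positive for large $N$, so $\Psi\ge F(n_\Sigma)=\varphi(1)$. Otherwise $F=t-\beta$ with $\beta\in\{1,2\}$. Then $\varphi(1)\le N$, $\varphi(f^{4k})=0$ and
\[ \Psi/m_\Sigma=n_\Sigma-\beta-\sum_{q\in\Sigma}(q-1)=|\Sigma|-k+3-\beta\ge0. \]
This completes the proof of the claim.

Finally let $\Sigma=\Pi$ and $S=\emptyset$. We have shown that either $\Psi\ge\varphi(1)/2$, or $\varphi(1)\le N$ and $\Psi/m_\Pi\ge1$. In both cases \eqref{eq:muPsi} is positive.
\end{proof}

At the primes dividing the order of the unit we modify a lattice that we already have. The spare room in Proposition~\ref{prop:pos} provides the projective summands needed for this.

\begin{proposition}\label{prop:bad}
The family $E^\Pi$ is realized over $\ZZ_\ell$ for every $\ell\in\Pi$.
\end{proposition}

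\begin{proof}
Put $n=N-\delta$, $G=S_n$ and $\Sigma=\Pi\setminus\{\ell\}$. Thus $n_\Sigma=n-\ell$ and $C_\Pi=\langle\gamma_\ell\rangle\times C_\Sigma$, with $\gamma_\ell$ of order $\ell$. By Proposition~\ref{prop:pos} and Lemma~\ref{lem:local}(3), some $v\colon C_\Sigma\to(\ZZ_\ell S_{n-\ell})^\times$ realizes $E^\Sigma$. Extend $v$ to $u_0\colon C_\Pi\to(\ZZ_\ell G)^\times$ by sending $\gamma_\ell$ to an $\ell$-cycle $\sigma$ on the remaining points. Then $u_0$ realizes the family $E^0$ given by
\[ E^0_T=E^\Sigma_T,\qquad E^0_{T\cup\{\ell\}}=x_\ell E^\Sigma_T\qquad(T\subseteq\Sigma). \]

\emph{Step 1: the difference $\Delta=E^\Pi-E^0$ is small.}
We have $\Delta_T\approx0$ in degree $n$ for all $T\subseteq\Pi$. For $T\notin\{\Sigma,\Pi\}$ this follows from Lemma~\ref{lem:approx}(1), and for $T=\Pi$ from Lemma~\ref{lem:approx}(2). For $T=\Sigma$ we have $E^\Pi_\Sigma\approx x_\Sigma\approx x_\Sigma-Z^\Sigma=E^0_\Sigma$, by \eqref{eq:Z} and because $N_\Sigma\le n$.

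For $T\subseteq\Sigma$ write
\[ \Delta_{T\cup\{\ell\}}=\sum_{0\le j\le n/\ell}x_\ell^jW^{(j)}_T,\qquad\Delta_T=\sum_{0\le j\le n/\ell}W^{(j)}_T+\ell\,W^{(*)}_T, \]
with the $W^{(j)}_T$ free of $x_\ell$. The congruences for $\Delta$ show that $W^{(j)}$ and $W^{(*)}$ are families on $\Sigma$, of degrees $n-j\ell$ and $n$. Their members have norm $O(N^{-49k})$ in these degrees. By Lemma~\ref{lem:local}(1), for each index $j$, including $j=*$, the function $\theta_{W^{(j)}}$ is the character of a difference $R_j^+-R_j^-$ of projective lattices in which each $P_\psi\otimes L_S$ has multiplicity $O(N^{-49k})\psi(1)$.

\emph{Step 2: removing the negative non-projective terms.}
For $0\le j\le n/\ell$ let $\sigma_j\in G$ be a product of $j$ disjoint $\ell$-cycles on the last $j\ell$ points. Inflate $R_j^\pm$ to the subgroup
\[ \langle(\sigma_j,\gamma_\ell)\rangle\times S_{n-j\ell}\times C_\Sigma\le G\times C_\Pi, \]
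and let $X_j^\pm$ be the induced lattice for $G\times C_\Pi$. For $\gamma\in C_\Sigma$, the character of $X_j^+-X_j^-$ at $(g,\gamma_\ell^i\gamma)$ is
\[ \frac{|C_G(g)|}{(n-j\ell)!}\sum_h\theta_{W^{(j)}}(h,\gamma), \]
summed over those $h\in S_{n-j\ell}$ for which $\sigma_j^ih$ is conjugate to $g$. This is exactly the contribution of the terms $W^{(j)}_T$ and $x_\ell^jW^{(j)}_T$ to $\theta_\Delta$. Write ${\uparrow}$ for induction from $G\times C_\Sigma$ to $G\times C_\Pi$. The terms $\ell\,W^{(*)}_T$ contribute the character of $R_*^+{\uparrow}-R_*^-{\uparrow}$.

By Mackey's formula, the restriction $V_j^\pm$ of $X_j^\pm$ to $G\times C_\Sigma$ is induced from $R_j^\pm$, so it is projective. Let $I$ be the augmentation ideal of $\ZZ_\ell\langle\gamma_\ell\rangle$, with $G\times C_\Sigma$ acting trivially. The lattice $X_j^-\oplus(X_j^-\otimes I)$ has the same character as $X_j^-\otimes\ZZ_\ell\langle\gamma_\ell\rangle\cong V_j^-{\uparrow}$. Put $U=R_*^-\oplus\bigoplus_jV_j^-$. Then $\theta_{E^\Pi}$ is the character of
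\[ \Big(M(u_0)\oplus R_*^+{\uparrow}\oplus\bigoplus_j\big(X_j^+\oplus(X_j^-\otimes I)\big)\Big)-U{\uparrow}. \]
All these lattices are projective over $G$. By Lemma~\ref{lem:local}(2), it remains to show that the projective lattice $U{\uparrow}$ is a direct summand of $M(u_0)$.

\emph{Step 3: counting projective summands.}
Projective summands lift from $\FF_\ell$ to $\ZZ_\ell$. By the Noether--Deuring theorem we may thus check the assertion over $\FF$. Let $D$ be a simple $\FF G$-module with Brauer character $\varphi$, and let $\lambda$ be a linear character of $C_\Sigma$ of order $m_S$. Let $\alpha$ and $\beta$ be the multiplicities of the projective cover of the simple $\FF[G\times C_\Pi]$-module $D\otimes\lambda$ as a summand of $\FF\otimes U{\uparrow}$ and of $\overline M=\FF\otimes M(u_0)$, respectively. We must show that $\alpha\le\beta$.

The number $\alpha$ is the multiplicity of $P_\varphi\otimes L_S$ in $U$. The multiplicity of $P_\varphi$ in the module induced from $P_\psi$ equals that of $\psi$ in the restriction of $\varphi$. So Step~1 and Lemma~\ref{lem:rank}(2) give
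\begin{equation}\label{eq:alpha}
\alpha=O(N^{1-49k})\varphi(1)=O(N^{21-9k})\max\{1,\varphi(f^{4k+2})\}.
\end{equation}

The number $\beta$ is the dimension of the space of homomorphisms $\overline M\to D\otimes\lambda$ that factor through a projective module. By Higman's criterion this space is the image of the trace map from the trivial subgroup. As $\overline M$ is projective over $G\times C_\Sigma$, it is the image of $1+\gamma_\ell+\dots+\gamma_\ell^{\ell-1}$ on $\Hom_{G\times C_\Sigma}(\overline M,D\otimes\lambda)$. By \eqref{eq:hom} we obtain
\[ \beta=\dim\hat\sigma\,\eta\,D, \]
where $\hat\sigma=1+\sigma+\dots+\sigma^{\ell-1}$ and $\eta\in\FF S_{n-\ell}$ is the idempotent projecting onto the $\lambda^{-1}$-eigenspace of $v$.

This dimension is at least the sum of the corresponding dimensions for the composition factors $D_1\otimes D_2$ of $D$ over $S_\ell\times S_{n-\ell}$. Let $\psi_1,\psi_2$ be the Brauer characters of $D_1,D_2$. By Lemma~\ref{lem:local}(3) and Proposition~\ref{prop:pos},
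\[ \dim\eta D_2\ge N^{-2k}\psi_2(f^{4k}). \]
By the Green correspondence, the restriction of $D_1$ to $N_{S_\ell}(\langle\sigma\rangle)=C_\ell\rtimes C_{\ell-1}$ has at most one non-projective indecomposable summand, and such a summand has dimension less than $\ell$. Hence $\dim\hat\sigma D_1=\lfloor\psi_1(1)/\ell\rfloor$. If $\psi_1(f^2)\ne0$, then $\psi_1(1)\ge\ell$ by James' result. So in all cases $\dim\hat\sigma D_1\ge\psi_1(f^2)/(2\ell)$. Now \eqref{eq:prod} yields
\[ \beta\ge N^{-2k-2}\varphi(f^{4k+2}). \]
If $\varphi(f^{4k+2})=0$, the integer $\alpha$ is zero by \eqref{eq:alpha}. Otherwise $\alpha\le\beta$, because $21-9k<-2k-2$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The family $E^\Pi$ has degree $n=N-\delta=3+\sum_{p\in\Pi}(p-1)$. It is realized over $\ZZ_\ell$ for $\ell\notin\Pi$ by Proposition~\ref{prop:pos} and Lemma~\ref{lem:local}(3), and for $\ell\in\Pi$ by Proposition~\ref{prop:bad}. Proposition~\ref{prop:pos} with $\ell>N$ gives $\mu_\emptyset(E^\Pi,\chi)>0$ for all ordinary irreducible $\chi$. By Lemma~\ref{lem:global}, $E^\Pi$ is realized by some $u\colon C_\Pi\to\V(\ZZ S_n)$. As $E^\Pi_{\{q\}}=x_q\ne1$ for all $q\in\Pi$, the homomorphism $u$ is injective.
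\end{proof}

\section{Applications}\label{sec:appl}

Let $\nu(m)$ be the sum of the prime powers in the prime factorization of $m$. The group $S_n$ has an element of order $m$ if and only if $\nu(m)\le n$.

\begin{lemma}\label{lem:combine}
Let $h\ge1$, and let $\Pi_1,\dots,\Pi_h$ be pairwise disjoint sets satisfying the hypotheses of Theorem~B. Suppose that each of their members divides $m$ exactly once. Then $\V(\ZZ A_n)$ has an element of order $m$ for all $n\ge\nu(m)-h$.
\end{lemma}

\begin{proof}
On disjoint sets of letters, take the units of orders $m_{\Pi_i}$ from Theorem~B and a permutation of order $m/\prod_im_{\Pi_i}$. They commute and have coprime orders, so their product has order $m$. As $|\Pi_i|\ge6$, this uses at most $\nu(m)-3h\le n-2$ letters. Finally, $S_{n-2}$ embeds in $A_n$.
\end{proof}

\begin{proof}[Proof of Theorem A(1)]
Let $m_0$ be the largest element order in $S_n$. Let $P$ be its largest prime divisor and $P'<2P$ the next prime. Suppose that $q^a$, with $a\ge2$, is the exact power of a prime $q$ in $m_0$. Since $m_0P'/q>m_0$, we have $\nu(m_0P'/q)>\nu(m_0)$. Hence $q^a-q^{a-1}<P'$, and $q^a<4P$. It follows that $P\to\infty$ with $n$, and that primes $q\ge2\sqrt P$ divide $m_0$ at most once.

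If two distinct primes $q,q'\in[2\sqrt P,P/2]$ did not divide $m_0$, then $m_0qq'/P>m_0$ would be an element order in $S_n$. So, with at most one exception, every prime in $[P^{2/3},P/2]$ divides $m_0$ exactly once.

Put $m=m_0P'/P$ and $h=P'-P$. Then $m>m_0$ and $\nu(m)\le n+h$. By Lemma~\ref{lem:combine}, it suffices to find $h$ disjoint sets as in Theorem~B among the non-exceptional primes in $[P^{2/3},P/2]$. The prime number theorem with its classical error term \cite[Chapter~18]{Da} gives $h=O(P/(\log P)^5)$.

Let $d\geq 3$ be an odd integer that is valid in Theorem~B for $k=36$ and $\epsilon=1/2$. Let $X$ consist of the primes below $P^{2/3}$, the possible exception, and at most $36h$ further primes. By Vinogradov's theorem \cite[Chapter~26]{Da}, every odd integer in $[P/(10d),P/2]$ has $\gg P^2/(\log P)^3$ representations as a sum of three primes. Only $O(P^2/(\log P)^5)$ of them involve a repeated prime or a member of $X$. So for large $n$ every such integer is a sum of three distinct primes outside $X$.

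Choose an odd $r\in[P/(4d),P/(2d)]$, and write $r-1=r_1+r_2$ with odd $r_1,r_2\ge P/(10d)$. Write each of $dr,r,r_1,r_2$ as a sum of three distinct primes outside $X$, adding primes to $X$ as they are used. The twelve primes form a set $\Gamma$ with
\[ N_\Gamma-i=(d+1-i)\,r+(i+1)(r-1)\qquad(1\le i\le d), \]
so $\Gamma$ is $d$-full. Repeating this gives $3h$ disjoint sets of this kind. The union of three of them has $36$ members, each at least $P^{2/3}$, and its sum is at most $3P$. It therefore satisfies the hypotheses of Theorem~B for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem A(2)]
Call $m$ \emph{good at $x$} if at least six primes in $(x,x^2]$ and at least three primes in $(x^4,x^8]$ divide $m$ exactly once. For large $x$, nine such primes satisfy the hypotheses of Theorem~B with $k=9$ and $\epsilon=1/9$, by Example~\ref{ex:triple}. By Lemma~\ref{lem:combine}, $n=\nu(m)-1$ then has the required property.

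For finitely many distinct primes $q$, the conditions ``$q$ divides $m$ exactly once'' are independent with respect to natural density, and have densities $(q-1)/q^2$. By Mertens' theorem, the sum of these densities over either interval tends to $\log2$ as $x\to\infty$. The two counts therefore tend to independent Poisson variables with mean $\log2$. So there is a $c>0$ such that, for all large $x$, the integers good at $x$ have density at least $c$. Being good at $x,x^8,x^{64},\dots$ depends on disjoint sets of primes. Hence the integers that are good at none of these values have upper density at most $(1-c)^i$ for every $i$.
\end{proof}

\begin{corollary}\label{cor:ZC}
There is an $n_0$ such that (ZC) fails for every finite group containing $A_{n_0}$. In particular it fails for the simple groups $A_n$ with $n\ge n_0$.
\end{corollary}

\begin{proof}
Let $u\in\V(\ZZ A_{n_0})$ be as in Theorem~A(1), and let $A_{n_0}\le G$. If $u$ were conjugate in $\QQ G$ to $g\in G$, its partial augmentation at the class of $g$ would be $1$. Some conjugate of $g$ would then lie in the support of $u$, hence in $A_{n_0}$. This is impossible, as $g$ and $u$ have the same order.
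\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} A.~B\"achle and M.~Caicedo, \emph{On the prime graph question for almost simple groups with an alternating socle}, Internat. J. Algebra Comput. \textbf{27} (2017), 333--347.

\bibitem{BM} A.~B\"achle and L.~Margolis, \emph{An application of blocks to torsion units in group rings}, Proc. Amer. Math. Soc. \textbf{147} (2019), 4221--4231.

\bibitem{CW} G.~Cliff and A.~Weiss, \emph{Finite groups of matrices over group rings}, Trans. Amer. Math. Soc. \textbf{352} (2000), 457--475.

\bibitem{CL} J.~A. Cohn and D.~Livingstone, \emph{On the structure of group algebras. I}, Canad. J. Math. \textbf{17} (1965), 583--593.

\bibitem{Da} H.~Davenport, \emph{Multiplicative Number Theory}, 3rd ed., Springer, 2000.

\bibitem{EM1} F.~Eisele and L.~Margolis, \emph{A counterexample to the first Zassenhaus conjecture}, Adv. Math. \textbf{339} (2018), 599--641.

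\bibitem{EM2} F.~Eisele and L.~Margolis, \emph{Units in blocks of defect 1 and the Zassenhaus conjecture}, arXiv:2212.06634.

\bibitem{HeBr} M.~Hertweck, \emph{Partial augmentations and Brauer character values of torsion units in group rings}, arXiv:math/0612429.

\bibitem{HeSolv} M.~Hertweck, \emph{The orders of torsion units in integral group rings of finite solvable groups}, Comm. Algebra \textbf{36} (2008), 3585--3588.

\bibitem{HeA6} M.~Hertweck, \emph{Zassenhaus conjecture for $A_6$}, Proc. Indian Acad. Sci. Math. Sci. \textbf{118} (2008), 189--195.

\bibitem{Ja1} G.~D. James, \emph{The Representation Theory of the Symmetric Groups}, Lecture Notes in Math. 682, Springer, 1978.

\bibitem{Ja2} G.~D. James, \emph{On the minimal dimensions of irreducible representations of symmetric groups}, Math. Proc. Cambridge Philos. Soc. \textbf{94} (1983), 417--424.

\bibitem{KR} V.~G. Kac and A.~K. Raina, \emph{Bombay Lectures on Highest Weight Representations of Infinite Dimensional Lie Algebras}, World Scientific, 1987.

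\bibitem{KK} W.~Kimmerle and A.~Konovalov, \emph{On the Gruenberg--Kegel graph of integral group rings of finite groups}, Internat. J. Algebra Comput. \textbf{27} (2017), 619--631.

\bibitem{Kl} A.~Kleshchev, \emph{Linear and Projective Representations of Symmetric Groups}, Cambridge University Press, 2005.

\bibitem{KLT} A.~Kleshchev, M.~Larsen and P.~H. Tiep, \emph{Level, rank, and tensor growth of representations of symmetric groups}, arXiv:2212.06256.

\bibitem{La} M.~Larsen, \emph{Sharp character bounds for symmetric groups in terms of partition length}, arXiv:2411.08265.

\bibitem{LP} I.~S. Luthar and I.~B.~S. Passi, \emph{Zassenhaus conjecture for $A_5$}, Proc. Indian Acad. Sci. Math. Sci. \textbf{99} (1989), 1--5.

\bibitem{MR} L.~Margolis and \'A.~del R\'io, \emph{Finite subgroups of group rings: a survey}, arXiv:1809.00718.

\bibitem{Se} S.~K. Sehgal, \emph{Units in Integral Group Rings}, Longman, 1993.

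\bibitem{We} A.~Weiss, \emph{Torsion units in integral group rings}, J. Reine Angew. Math. \textbf{415} (1991), 175--187.

\bibitem{Za} H.~Zassenhaus, \emph{On the torsion units of finite group rings}, Studies in Mathematics (in honor of A.~Almeida Costa), Lisbon, 1974, 119--126.

\end{thebibliography}

\end{document}
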